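\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,esint}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\dd}{\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
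\newcommand{\re}{\operatorname{Re}}

\title{Entire Curves on Varieties Not of General Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lang conjectured that the entire curves in a projective manifold which is
not of general type have Zariski dense union. We prove this for all
manifolds with a good minimal model, and hence unconditionally in
dimension three. The main step is a Runge theorem for the regular locus of
a klt variety with numerically trivial canonical class. We alternately
choose a generic jet of a holomorphic disk and enlarge its source. The
enlargement uses the Ricci trace of Du, Guo, and Xie, with holonomy
supplying the strict gain that positive curvature supplies on a Fano
manifold.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{The location problem}

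We construct entire curves, that is, nonconstant holomorphic maps from
$\C$, through general points of varieties which are not of general type.
Lang~\cite{Lang} proposed that general type is characterized by the
existence of a proper subvariety containing every entire curve. One
direction strengthens the Green--Griffiths conjecture. We are concerned
with the other.

\begin{conjecture}[Lang]\label{conj}
If a connected complex projective manifold is not of general type, then
the union of its entire curves is Zariski dense.
\end{conjecture}

For surfaces this follows from the classification and the elliptic curves
on K3 surfaces~\cite{MM}. In higher dimension, OpenAI~\cite{OAI} recently
proved that a compact K\"ahler manifold with no entire curve has ample
canonical bundle; see also~\cite{Iwai,LSWZ}. Zhang~\cite{Zhang} obtained
general type from nefness of the canonical bundle and a bounded Kobayashi
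indicatrix at one point. Qin and Tian~\cite{QT} proved that
pseudo-Kobayashi hyperbolic projective varieties are of general type.
These theorems provide large disks in general position. They do not locate
any entire curve, because Brody's reparametrization moves the centers and
its limits may all lie in one subvariety.

The minimal model program reduces Conjecture~\ref{conj} to varieties with
numerically trivial canonical class. From dimension three on, these
varieties are singular, and the canonical bundle of a resolution need not
be numerically trivial. Dense entire curves are known on rationally
connected manifolds~\cite{CW}, and the Oka property is known for those
manifolds~\cite{ADGWX}, for K3 surfaces~\cite{OAIK3}, and for particular
Calabi--Yau manifolds~\cite{XZ,ADGWX2}. Those constructions start from
special curves or fibrations, which we do not assume.

Our starting point is the construction of rational curves by Du, Guo, and
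Xie~\cite{DGX}. They trace the second variation of the area of a disk over
a holomorphic frame that is unitary on the boundary, and alternate the
resulting deformations with enlargements of the source. Their area cap
comes from positive Ricci curvature. In our setting the Ricci curvature
vanishes and the area must be allowed to grow.

\subsection{Main results}

A \emph{good minimal model} of $X$ is a birational projective variety with
terminal singularities and semiample canonical class.

\begin{theorem}\label{thm:lang}
Let $X$ be a connected complex projective manifold which is not of general
type. Suppose that $X$ is uniruled or has a good minimal model. Then every
point of a dense Zariski open subset of $X$ lies on an entire curve. If
$\kappa(X)=0$, this curve can be chosen with dense image in $X$.
\end{theorem}

Density refers to the Euclidean topology unless we say otherwise. The
known cases of the minimal model program give an unconditional statement.

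\begin{corollary}\label{cor:three}
Conjecture~\ref{conj} holds if $\dim X\le3$, and also if
$\kappa(X)\ge\max\{0,\dim X-3\}$. Every projective threefold of Kodaira
dimension zero contains a dense entire curve.
\end{corollary}

The last assertion is a case of Campana's conjecture on special
manifolds~\cite{Campana}. In the remaining cases, Theorem~\ref{thm:lang}
derives Conjecture~\ref{conj} from the existence of good minimal models,
which we do not prove. The analytic theorem behind it is unconditional.

\begin{theorem}\label{thm:runge}
Let $Z$ be a normal projective klt variety with $K_Z\equiv0$. Let
$V\subset Z_{\rm reg}$ be a Zariski open set whose complement in $Z$ has
codimension at least two. Every holomorphic map $F_0:\D\to V$ is a locally
uniform limit of holomorphic maps $\C\to V$ with dense image. These maps
can be chosen to agree with $F_0$ to any given finite order at $0$.
\end{theorem}

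\subsection{The disk operations and their quantitative control}

We keep the disk close to $F_0$ by a barrier supported on an inner disk.
At stage $k$ we also fix its $k$-jet, and allow area of order
$k^2/\log k$. The barrier contributes to the second variation with the
wrong sign, so we need variation fields which it hardly detects.

The first operation provides them. For most jets, \emph{every} disk with
that jet and within the area cap is free in a quantitative sense. This is
an effective analogue of the freeness of rational curves through very
general points~\cite{KMM}. The logarithm in the cap pays for a B\'ezout
bound.

The second operation enlarges the source. We minimize a weighted area,
with a reward for the radius. Let $G$ be the Gram matrix of the
boundary-unitary frame of a minimizer. Ricci flatness gives $\det G=1$,
while the traced second variation forces $\tr G$ to be close to $n$ near
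the boundary. The frame is therefore almost parallel there. If the radius
could not be increased, the disk would move fast near its boundary, and so
would follow directions on which the curvature vanishes. Irreducible
holonomy excludes this. The logarithm of the radius thus grows by at least
$c/\log k$. Since $k$ increases geometrically, these gains have infinite
sum.

To treat singularities, we work with almost Ricci-flat metrics on a
resolution and penalize intersections with the exceptional divisor. The
penalty can be arbitrarily strong while its traced second variation stays
bounded above. Its first variation has no evident bound. We control it
through the second variation, by placing the penalty inside a concave
function.

\par\smallskip\noindent{\bfseries Plan of the paper.}
Section~\ref{sec:construction} states the two operations and iterates
them. Section~\ref{sec:trace} contains the trace formulas and the gain
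from holonomy. The two operations are established in
Sections~\ref{sec:free} and~\ref{sec:enlarge}. The results above are
deduced in Section~\ref{sec:app}.

\section{Construction of large disks in the regular locus}
\label{sec:construction}

\subsection{Normalized disks and the two operations}

Until Section~\ref{sec:app}, let $Z$ be an irreducible Calabi--Yau or
irreducible holomorphic symplectic variety of dimension $n\ge2$, in the
sense of~\cite{GGK,HP}. We use the following properties. The variety $Z$
is projective with canonical singularities and $K_Z\sim0$. The class of a
Fubini--Study form contains a current with bounded potentials which is a
Ricci-flat K\"ahler metric $\omega$ on $U=Z_{\rm reg}$~\cite{EGZ}. The
holonomy of $\omega$ is $SU(n)$ or $Sp(n/2)$~\cite{GGK}. In particular,
$\omega$ is not flat, and parallel transport is transitive on unit tangent
vectors.

Fix a projective resolution $Y\to Z$ which is an isomorphism over $U$,
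with $E=Y\setminus U$ a divisor. Let $\alpha$ be the pullback of the
Fubini--Study form, and let $\Omega$ be the pullback of a generator of
$K_Z$. It is a holomorphic $n$-form with zeros only in $E$. Let $\omega_0$
be the Fubini--Study metric of an embedding of $Y$. We identify real
$(1,1)$-forms with Hermitian forms, so that $\dd u=(u_{i\bar j})$ and
$f^*\beta=\beta(f',f')\,dA$. Write $\D_r=\{|z|<r\}$ and $\D=\D_1$.

\begin{theorem}\label{thm:disk}
Let $F_0$ be holomorphic near $\overline\D$ with values in $U$. Let
$0<r_0<1<R$ and $k_0\ge1$. Then $F_0$ is a uniform limit on
$\overline\D_{r_0}$ of maps into $U$ which are holomorphic near
$\overline\D_R$ and agree with $F_0$ modulo $z^{k_0}$.
\end{theorem}

Fix radii $r_0<\rho_0<\rho_1<\dots<\rho_5<e^{s_-}<1$ and a smooth
embedding $\iota$ of $Y$ in a Euclidean space. Let $\chi_0$ be the square
of a smooth function supported in $\D_{\rho_0}$, with $\chi_0>0$ on
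$\overline\D_{r_0}$. For $\eta_0>0$ define the \emph{barrier}
\[
 W(F)=\frac1{\eta_0-I_1}+\frac1{\eta_0-I_2},\qquad
 I_1=\int\chi_0(F^*\omega_0-F_0^*\omega_0),\qquad
 I_2=\int_{\D_{\rho_0}}|\iota F-\iota F_0|^2,
\]
with $W=+\infty$ unless $I_1,I_2<\eta_0$. As $\eta_0\to0$, holomorphic
maps with finite barrier converge to $F_0$ uniformly on
$\overline\D_{r_0}$. Indeed, they converge in $L^2$. Lower semicontinuity
of area and $I_1<\eta_0$ then exclude concentration of area in
$\{\chi_0>0\}$, and the small-area derivative estimate applies.

Fix $\eta_0$ small enough for the desired accuracy. Choose homogeneous
coordinates $Z_0,Z_1,\dots$ on the ambient space of $Y$ such that
$Z_1/Z_0,\dots,Z_n/Z_0$ form a chart in $U$ at $x_0=F_0(0)$. After
decreasing $\eta_0$, there is $r_*<r_0/2$ such that every map with finite
barrier sends $\overline\D_{2r_*}$ into a fixed compact part of this
chart. A \emph{$k$-jet} means a Taylor polynomial modulo $z^k$ in the
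chart, with value $x_0$ at $0$. Polynomials carry the Hardy norm of
$\D_{r_*}$ and the associated Lebesgue measure. Constants $C,c>0$ may
change from line to line, and depend only on the data fixed so far.

Set $H_k=k^2/\log k$. For a $k$-jet $J$, let $\cA_k(J)$ be the class of
holomorphic maps $F:\D_{\rho_5}\to Y$ with jet $J$ and
\begin{equation}\label{eq:cap}
 \frac1\pi\int_{\D_{\rho_5}}F^*\alpha+W(F)\le4H_k.
\end{equation}
Given $C_1\ge1$, call $F$ \emph{$k$-free} if $F^*T_Y$ has holomorphic
sections $\xi_1,\dots,\xi_n$ on $\D_{\rho_1}$ with
\begin{equation}\label{eq:free}
 \int_{\D_{\rho_1}}|\xi_i|_{\omega_0}^2\le1,\qquad
 \sup_{\D_{r_*}}|\Omega(\xi_1,\dots,\xi_n)|\ge e^{-C_1k}.
\end{equation}
Call $J$ \emph{good} if every member of $\cA_k(J)$ is $k$-free.

\begin{proposition}\label{prop:free}
For every $C_0$ there is $C_1$ with the following property. Let $\ell$ be
sufficiently large, let $1\le k\le\ell/(4n)$, and let $J$ be a $k$-jet.
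In the affine space of $\ell$-jets extending $J$, all jets outside a
closed set $S$ of measure at most $e^{-C_0\ell^2}$ are good.
\end{proposition}

A \emph{state} is a triple $(k,J,s)$ such that $J$ is a good $k$-jet and
some map $F$ into $U$, holomorphic near $\overline\D_{e^s}$, has jet $J$
and satisfies
\[
 \frac1\pi\int_{\D_{e^s}}F^*\alpha+W(F)\le H_k.
\]

\begin{proposition}\label{prop:enlarge}
Let $C_0$ be sufficiently large, and take $C_1$ from
Proposition~\ref{prop:free}. There are an integer $A\ge4n$ and $c_*>0$
such that, for all large $k$, every state $(k,J,s_0)$ with
$0\le s_0\le\log R$ gives a state
\[
 (Ak,\ J',\ s_0+c_*/\log k)
\]
in which $J'$ extends $J$.
\end{proposition}

\subsection{Iteration}

We use Forstneri\v c's graph theorem~\cite[Theorem~1.2]{For07}. If $f$ is
continuous on $\overline\D$ and holomorphic on $\D$, a neighborhood of its
graph in $\C\times Y$ is biholomorphic, over $\C$, to an open subset of
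$\C\times\C^n$. We call these \emph{graph coordinates}.

\begin{proof}[Proof of Theorem~\ref{thm:disk}]
In graph coordinates, add to $F_0$ the polynomials
$\sum_{k_0\le j<k}p_jz^j$ with $|p_j|\le c2^{-j}$. For small $c$ these
disks lie in $U$ and have uniformly bounded area and barrier. Their
$k$-jets depend on $(p_j)$ in a triangular way, with one fixed invertible
matrix on the diagonal. They therefore fill a set of measure at least
$e^{-Ck^2}$. Take $C_0>C$, large enough for
Proposition~\ref{prop:enlarge}. Proposition~\ref{prop:free} gives a state
$(k,J,0)$ with $k$ large and $J\equiv F_0$ modulo $z^{k_0}$. Since
$\sum_j1/\log(A^jk)=\infty$, finitely many enlargements give a state with
$s>\log R$. Its disk has finite barrier and the required jet.
\end{proof}

\section{Ricci traces on a resolution}\label{sec:trace}

\subsection{Variation formulas}

For a closed real $(1,1)$-form $\beta$, a weight $w$, and $f:\D\to Y$, put
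\[
 A_w^\beta(f)=\frac1\pi\int_\D w\,f^*\beta,\qquad
 T_z^\beta(f)=\frac1\pi\int_\D
   \log\Bigl|\frac{1-\bar z\zeta}{z-\zeta}\Bigr|^2f^*\beta(\zeta),\qquad
 T^\beta=T_0^\beta.
\]
Thus $A_1^\beta$ is the area divided by $\pi$. Let $f_\tau$ be a
holomorphic family with velocity $\xi$ at $\tau=0$. For a functional
$\mathcal F$, write $\partial\mathcal F(\xi)$ and $\cL\mathcal F(\xi)$ for
$\partial_\tau\mathcal F(f_\tau)$ and
$\partial_\tau\partial_{\bar\tau}\mathcal F(f_\tau)$ at $0$. Closedness
gives, as in~\cite{DGX},
\begin{equation}\label{eq:closed}
 \partial_\tau\beta(f',f')=\partial_z\beta(\xi,f'),\qquad
 \partial_\tau\partial_{\bar\tau}\beta(f',f')
   =\partial_z\partial_{\bar z}\beta(\xi,\xi).
\end{equation}
If $w$ is radial and superharmonic and vanishes on $\partial\D$, let
$\sigma=-\pi^{-1}w_{z\bar z}\,dA$, with total mass $|\sigma|$. Green's
formula gives
\begin{equation}\label{eq:green}
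 \cL A_w^\beta(\xi)=|\sigma|\fint_{\partial\D}\beta(\xi,\xi)
   -\int\beta(\xi,\xi)\,d\sigma.
\end{equation}
For $T^\beta$, the measure $\sigma$ is the unit mass at $0$.

To prevent bubbling we use the Green energy of the area measure, as do Li,
Sun, Wang, and Zhou~\cite{LSWZ}. For a K\"ahler metric $g$ it is
$\cE(f)=\pi^{-1}\int_\D T_z^g(f)\,f^*g\ge0$. The following lemma collects
formulas of the kind used in~\cite{DGX,OAI,LSWZ}.

\begin{lemma}\label{lem:frame}
Let $g$ be a K\"ahler metric on $Y$. Suppose that $f:\D\to Y$ is
holomorphic and has area $O(1-r)$ on $\{r<|z|<1\}$. Then $f^*T_Y$ has a
holomorphic frame $e$, continuous on $\overline\D$ and unitary on
$\partial\D$, in which the coefficients of $f'$ lie in the Hardy space
$H^2$. Its Gram matrix satisfies $\log\det G(z)=T_z^{\Ric}(f)$, where
$\Ric=-\dd\log\det g$.

Let $b$ and the coefficients of a section $\xi$ be holomorphic near
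$\overline\D$. Then $\xi$ is the velocity of a holomorphic family to which
\eqref{eq:green} applies. For every finite Blaschke product $B$,
\begin{gather}
 \cL A_1^g(\xi)\le\cL A_1^g(B\xi),\qquad
 \sum_i\cL A_1^g(be_i)\le\frac n\pi\int_\D|b'|^2
   +C_g\|b\|_\infty^2A_1^g(f),\label{eq:area}\\
 \cL\cE(\xi)\le\int_{\partial\D}|\xi|^2d\nu,\label{eq:energy}
\end{gather}
where $\nu$ is a positive measure of mass $2A_1^g(f)$, independent of
$\xi$.
\end{lemma}

\begin{proof}
The small-area estimate gives $|f'|=O((1-|z|)^{-1/2})$, so $f$ is
continuous on $\overline\D$. In graph coordinates, the circle means of
$|f'|^2$ increase with the radius, and the area hypothesis bounds them.
Thus $f'\in H^2$, and the metric matrix along $\partial\D$ is in
$W^{1,2}$. Wiener--Masani factorization~\cite{WM} in this Banach
algebra~\cite{CG} gives the frame, with $e'\in H^2$. Hence $f$ and $e$
belong to $W^{1,4}(\D)$, and the functionals are smooth along
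$f+\tau\xi$. The formula for $\log\det G$ follows from its Laplacian and
its zero boundary values.

By \eqref{eq:closed}, $\cL A_1^g(\xi)$ is the limit of
$(1-r^2)^{-1}(\fint_{\partial\D}|\xi|^2-\fint_{\partial\D_r}|\xi|^2)$.
This proves the first inequality in \eqref{eq:area}. The circle means of
$\tr G-n-\log\det G$ are $O((1-r)^2)$. If $P$ denotes harmonic extension,
the trace in \eqref{eq:area} is therefore
$\pi^{-1}(n\int|b'|^2-\int P[|b|^2]f^*\Ric)$.

Finally, put $u=\partial_\tau T_z^g(f_\tau)$. It vanishes on $\partial\D$
and satisfies $-u_{z\bar z}=\partial_zg(\xi,f')$. Integration by parts
gives $\int|u_{\bar z}|^2\le\int|\xi|^2|f'|^2$. Consequently
\[
 \frac\pi2\cL\cE(\xi)=\int(P[|\xi|^2]-|\xi|^2)|f'|^2+\int|u_{\bar z}|^2
 \le\int P[|\xi|^2]\,|f'|^2.\qedhere
\]
\end{proof}

\subsection{Almost Ricci-flat metrics}

Normalize $\Omega$ so that $\int|\Omega|_{\omega_0}^2\omega_0^n=\int\alpha^n$.
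By Yau's theorem~\cite{Yau}, there are K\"ahler metrics
\[
 g=g_\delta=\alpha+\delta\omega_0+\dd u_\delta,\qquad
 g^n=c_\delta(|\Omega|_{\omega_0}^2+\delta)\,\omega_0^n,\qquad
 \sup u_\delta=0.
\]
As $\delta\to0$, we have $c_\delta\to1$, $|u_\delta|\le C$, and
$g_\delta\to\omega$ smoothly on compact subsets of $U$;
see~\cite{EGZ,DP,Gue}. Unmarked norms of tangent vectors now refer to $g$.

Since $\alpha$ is big, there is a quasi-plurisubharmonic function
$\varrho\le0$, finite at $x_0$, with $\omega_0\le C\alpha+\dd\varrho$.
For finite-area disks with $f(0)=x_0$, Jensen's formula gives a constant
$C_Y$ such that
\begin{equation}\label{eq:jensen}
 T^{\omega_0}(f)\le C_Y\bigl(1+\min\{T^\alpha(f),T^g(f)\}\bigr).
\end{equation}

The next lemma constructs the penalty. The integral estimate in its proof
follows Guenancia~\cite{Gue}.

\begin{lemma}\label{lem:penalty}
There are smooth closed forms $\theta_\delta$ with
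$\tr_g\theta_\delta\le1$, constants $p_\delta$, and numbers
$\Gamma_\delta\to\infty$ with the following properties. For finite-area
disks with $f(0)=x_0$, the functional $\cP=T^{\theta_\delta}+p_\delta$
satisfies
\[
 \cP(f)\ge\Gamma_\delta\sum_{f(a)\in E}\log|a|^{-2},\qquad
 \cP(f)\ge\Gamma_\delta\fint_{|z|=r}\bigl(T_z^{\Ric}(f)\bigr)^-
 \quad(0\le r<1).
\]
If $f$ is fixed and holomorphic near $\overline\D$ with values in $U$,
then $\cP(f)\to0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Let $\mathsf s$ define the exceptional divisor
$E'=E+\operatorname{div}\Omega$. Choose a metric, of curvature $\Theta$,
with $|\mathsf s|\le|\Omega|_{\omega_0}$. Set
\[
 v=\log(1+\delta/|\mathsf s|^2),\qquad
 \theta'=\Theta+\dd\log(|\mathsf s|^2+\delta)
 \ge-\frac{C\delta}{|\mathsf s|^2+\delta}\,\omega_0.
\]
The masses of $\omega_0\wedge g^{n-1}$ tend to
$\int_U\omega_0\wedge\omega^{n-1}$, because $\omega$ has bounded
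potentials. No mass therefore escapes to $E$, and the negative part of
$\tr_g\theta'$ tends to zero in $L^1(g^n)$. Also
$\int\theta'\wedge g^{n-1}\to0$, since $E'\cdot\alpha^{n-1}=0$. Thus
$\tr_g\theta'\to0$ both in $L^1(g^n)$ and locally uniformly on $U$.

Choose smooth functions $a_\delta>|\tr_g\theta'|$ tending to zero in the
same two senses. Fix a nonzero bump function $\chi\ge0$ on $U$, and solve
\[
 \tr_g\dd v_1=-a_\delta+\epsilon_\delta\chi,\qquad \min v_1=0.
\]
The constants $\epsilon_\delta$ required for solvability tend to zero. The
minimum is attained in the support of $\chi$, so Harnack's inequality
gives $v_1\to0$ locally uniformly on $U$. Put
$\theta_\delta=\Gamma_\delta(\theta'+\dd v_1)$ and
$p_\delta=\Gamma_\delta(v+v_1)(x_0)$. Let $\Gamma_\delta\to\infty$ so
slowly that $\tr_g\theta_\delta\le1$ and $\Gamma_\delta(v+v_1)\to0$
locally uniformly on $U$.

For $f$ holomorphic near $\overline\D$, the Poincar\'e--Lelong formula
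shows that
\[
 \mathcal H(z)=(v+v_1)(f(z))+T_z^{\theta'+\dd v_1}(f)
\]
is the Green potential of $f^*E'$ plus the Poisson integral of
$(v+v_1)\circ f$. It is nonnegative and superharmonic, and
$\cP(f)=\Gamma_\delta\mathcal H(0)$. The same formula for $\Omega$, with
$v_0=\log(1+\delta/|\Omega|_{\omega_0}^2)\le v$, gives
$v_0(f(z))-T_z^{\Ric}(f)\le\mathcal H(z)$. All assertions follow for such
$f$. The inequalities pass to finite-area disks by dilation.
\end{proof}

We also need a function that pushes disks away from $E$. Choose a smooth
positive function on $Y$ which has mean one for $\omega^n$ and equals
$4^n$ outside a compact set $O\subset U$. Yau's theorem and the uniform
estimate~\cite{DP} give smooth functions $\psi=\psi_\delta$ such that, for
small $\delta$,
\begin{equation}\label{eq:psi}
 |\psi|\le C,\qquad g+\dd\psi>0,\qquad
 (g+\dd\psi)^n\ge3^ng^n\quad\text{outside }O.
\end{equation}

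\subsection{The gain from holonomy}

For any holomorphic frame $e$ along a disk, define its \emph{defect} by
\[
 D(e)=\tr G-n-\log\det G\ge0.
\]
It vanishes exactly where $e$ is unitary. Moreover, $\tr G\le2D(e)+2n$ and
$\log\|G^{-1}\|\le D(e)+1$. If $\phi:\D_3\to Y$ and
$\phi'=\sum c_ie_i$, subharmonicity of $\log|c|$ consequently gives
\begin{equation}\label{eq:submean}
 \log|c(x)|^2\le\log\int_{\D_2}|\phi'|^2+C\int_{\D_2}D(e)+C
 \qquad(|x|\le3/2).
\end{equation}

Fix an open set $O'$ with $O\subset O'\Subset U$. For small $r_1$, let
$\mathcal U$ be the set of pairs $(x,x')$ with $x\in O'$ and
$0<\operatorname{dist}_\omega(x,x')<r_1$. Let $v$ be the unit initial
vector of the short geodesic from $x$ to $x'$, and let $\Pi$ be parallel
transport along it. Call the pair \emph{flat} if the curvature
endomorphism $\Rm(v,\bar v)$ vanishes. For a unitary basis $(e_i)$ at $x$,
put
\[
 \square\Psi=\sum_i\dd\Psi(e_i\oplus\Pi e_i,\ e_i\oplus\Pi e_i).
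\]

\begin{lemma}\label{lem:pairs}
If $r_1$ is small, then for every compact $\mathcal C\subset\mathcal U$
there is $\Psi\in C_c^\infty(\mathcal U)$ with $\square\Psi\ge-1/4$ at all
flat pairs and $\square\Psi\ge4n$ at the flat pairs in $\mathcal C$.
\end{lemma}

\begin{proof}
The metric $\omega$ is real analytic, and so is $Q(v)=|\Rm(v,\bar v)|^2$
on the unit sphere bundle. The closed set where $Q$ and all its iterated
horizontal derivatives vanish is therefore invariant under parallel
transport along geodesics, and hence along all paths. It is empty, since
parallel transport is transitive and $\omega$ is not flat.

Let $\mathcal V$ be the distribution of vectors $\xi\oplus\Pi\xi$ on
$\mathcal U$. It is tangent to the level sets of the distance $d$, which
we identify with the sphere bundle. By the Jacobi equation, $\mathcal V$
tends smoothly to the horizontal distribution as $d\to0$. For small $r_1$,
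compactness shows that $Q$ and its iterated derivatives along $\mathcal V$
have no common zero in $\mathcal U$.

Let $\mu$ be a finite positive measure on the flat pairs which annihilates
every $\square\Psi$. If a smooth real function $u$ vanishes on its
support, testing with $\Psi=\chi u^2$, $\chi\ge0$, shows that the
derivatives of $u$ along $\mathcal V$ vanish there too. Starting with
$u=Q$, we get $\mu=0$. By Hahn--Banach, the functions $\square\Psi-\chi$
with $\chi\ge0$ are dense in the space $C_0$ of the flat pairs.
Approximate within $1/4$ a nonnegative function equal to $4n+1$ on
$\mathcal C$.
\end{proof}

The next proposition takes the place of positive Ricci curvature.

\begin{proposition}\label{prop:gain}
Let $0<\eta<1$. There are constants $C_\eta,\epsilon_\eta>0$ and, for all
small $\delta$, a functional $\cR_0$ on holomorphic maps $\phi:\D_3\to Y$
with the following properties. It depends smoothly on the restriction of
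$\phi$ to a fixed compact subdisk, and:
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item $|\cR_0|\le C_\eta$ and $\cL\cR_0(\xi)\ge-C_\eta\int_{\D_3}|\xi|^2$.
\item If $e$ is a holomorphic frame with
$\int_{\D_3}D(e)\le\epsilon_\eta$, then $\sum_i\cL\cR_0(e_i)\ge-2n$.
\item If in addition $\phi'=\sum c_ie_i$ and
$|c(0)|^2\ge\max\{C_\eta,\eta\int_{\D_3}|\phi'|^2\}$, then
$\sum_i\cL\cR_0(e_i)\ge n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathfrak a(\phi)=\int\chi^2|\phi'|^2$, where $0\le\chi\le1$ is a
cutoff in $\D_3$ equal to one on $\D_2$. If $\int D(e)\le1$, then
\eqref{eq:submean} gives $|c|^2\le C_3\mathfrak a$ on $\D_{3/2}$, with
$C_3\ge1$ absolute. In case (iii), subharmonicity gives
$|c|^2\ge\eta'\mathfrak a$ on at least nine tenths of $\D$, where
$\eta'=C_3(\eta/C_3)^{10}$.

A holomorphic map on $\D_3$ with small area and center in $\overline{O'}$
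sends $\D_2$ into a small coordinate ball. This follows from the
length--area inequality and the monotonicity of area, and is uniform in
small $\delta$. Choose $r_2<r_1$ so small that it applies whenever
$|c|\le r_2$ and $\int D(e)\le1$. Put $r_3=r_2\sqrt{\eta'/2C_3}$, and take
$\Psi$ from Lemma~\ref{lem:pairs} for
$\mathcal C=\{x\in O,\ r_3\le\operatorname{dist}_\omega(x,x')\le r_2\}$.
Extend $\Psi$ by zero to $Y\times Y$.

There is $\epsilon'>0$ with the following property. Suppose that
$\delta\le\epsilon'$, that $\int_{\D_3}D(e)\le\epsilon'$, and that
$|c|\le r_2$ and $|c'|\le\epsilon'$ on $\D_3$. Then
\begin{equation}\label{eq:micro}
 \sum_i\cL\bigl[\Psi(\phi(0),\phi(1))\bigr](e_i)\ge
 \begin{cases}
 3n,&\text{if }\phi(0)\in O\text{ and }|c(0)|\ge r_3,\\
 -1/2,&\text{in all cases}.
 \end{cases}
\end{equation}
Indeed, counterexamples with $\epsilon'\to0$ would have centers in
$\overline{O'}$. A subsequence of the maps and frames would converge on
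$\D_2$. The limit frame is holomorphic and unitary, hence parallel, and
the limit of $c$ is constant. Thus $\Rm(\phi',\overline{\phi'})=0$, and
$\phi|_{[0,1]}$ is a geodesic of length $|c|$. Its endpoints form a flat
pair or lie outside the support of $\Psi$. This contradicts the choice of
$\Psi$.

Choose a smooth $\vartheta\ge0$ supported in $[r_2^2/2C_3,r_2^2/C_3]$ with
$\int_0^\infty\vartheta(r^2)\,dr/r=1$. For small $r_4>0$, define
\[
 \cR_0(\phi)=\fint_\D\psi(\phi(x))\,dA
 +\int_0^{r_4}\vartheta(r^2\mathfrak a)
   \fint_\D\Psi(\phi(x),\phi(x+r))\,dA\,\frac{dr}r.
\]
By \eqref{eq:closed}, $|\partial\mathfrak a(\xi)|^2\le
C\mathfrak a\int|\xi|^2$ and $|\cL\mathfrak a(\xi)|\le C\int|\xi|^2$. The
terms of $\cL\cR_0$ in which $\vartheta$ is differentiated are therefore
bounded by $C_\Psi r_4\int|\xi|^2$. Together with \eqref{eq:psi}, this
proves (i).

Fix $x\in\D$ and $r\le r_4$ with $\vartheta(r^2\mathfrak a)\ne0$. The
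rescaled map $\phi(x+r\,\cdot)$ has coefficient vector $rc$, of norm at
most $r_2$. Its derivative is $O(r_4)$ by Cauchy's estimate. Its defect
has integral at most $\epsilon'$, except for $x$ in a set of measure
$C\epsilon_\eta/\epsilon'$. Thus \eqref{eq:micro} applies off this set.
The set itself contributes an arbitrarily small error, because
$\tr G\le2D(e)+2n$. Finally, \eqref{eq:psi} and the arithmetic--geometric
mean inequality give
\[
 \sum_i\dd\psi(e_i,e_i)\ge-\tr G+3n(\det G)^{1/n}\mathbf1_{\{\phi\notin O\}}.
\]
Up to errors tending to zero with $r_4$ and $\epsilon_\eta$, the trace is
thus at least $-n-1/2$. In case (iii), enlarge $C_\eta$ so that every $r$
with $\vartheta(r^2\mathfrak a)\ne0$ is at most $r_4$. On nine tenths of
$\D$ we then have $r|c(x)|\ge r_3$, and one of the two terms of $\cR_0$
gains $3n$. Since $-n-1/2+2.7n>n$, this proves (ii) and (iii).
\end{proof}

\section{Freeness of disks with a generic jet}\label{sec:free}

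\subsection{A quantitative Sard lemma}

We need a form of Yomdin's theorem on near-critical values~\cite{Yomdin}
with explicit dependence on the dimension.

\begin{lemma}\label{lem:sard}
Let $P:\R^d\to\R^d$ be polynomial of degree at most $d$, where $d\ge2$.
Let $\mathsf J:\R^d\to\R^m$ be a coordinate projection. Let $\mathcal Z$
be the set of $p$ such that $P(p)=0$, $|p|\le d$, and the $m$-dimensional
Jacobian of $\mathsf J$ on $\ker dP(p)$ is less than $\epsilon$. Then the
closure of $\mathsf J(\mathcal Z)$ has measure at most $\epsilon d^{Cd}$,
with $C$ absolute.
\end{lemma}

\begin{proof}
The image is semialgebraic, so closure does not change its measure. Put
$H=I+\lambda\,dP^{\mathsf T}dP$ and
$j_\lambda=\det(\mathsf JH^{-1}\mathsf J^{\mathsf T})$. As
$\lambda\to\infty$, $j_\lambda$ decreases to the square of the Jacobian in
the statement. It suffices to bound the image of
$\mathcal Z_\lambda=\mathcal Z\cap\{j_\lambda<\epsilon^2\}$ uniformly in
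$\lambda$.

The proper rational function
$u=|p|^2/d^2+\lambda|P|^2+j_\lambda/\epsilon^2$ is less than $2$ on
$\mathcal Z_\lambda$. Add a small generic linear function to $u$, and let
$\Sigma$ be the set of its critical points along the fibers of
$\mathsf J$. By Sard's theorem, $\Sigma$ is a smooth $m$-manifold, cut out
transversely by equations of degree at most $d^C$. Minimization on each
fiber shows that
$\mathsf J(\mathcal Z_\lambda)\subset\mathsf J(\Sigma\cap\{u<3\})$.

The last set has measure at most $2\epsilon$ times the $H$-volume of
$\Sigma\cap\{u<3\}$. This is the Euclidean volume of its image under
$p\mapsto(p,\sqrt\lambda P(p))$, which lies in a ball of radius $2d$.
Bound that volume by the sum of the projections to the coordinate
$m$-planes, counted with multiplicity. There are at most $4^d$ such
planes, and B\'ezout's theorem bounds the number of nondegenerate
preimages of a point by $d^{Cd}$.
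\end{proof}

\subsection{An algebraic model}

We truncate a disk modulo a power of a Jacobian minor, as in Artin
approximation and Drinfeld's model of the arc space~\cite{Drinfeld}. This
requires no derivative bound for the disk.

\begin{proof}[Proof of Proposition~\ref{prop:free}]
Put $H=H_\ell$, and let $F\in\cA_\ell(J+y)$, where $z^k$ divides $y$.
Choose $\operatorname{codim}Y$ homogeneous polynomials $P=(P_j)$ vanishing
on $Y$ such that
\[
 Q=Z_0\det(\partial P_j/\partial Z_{n+i})_{i,j}
\]
does not vanish at $x_0$.

\emph{Truncation.} Choose a homogeneous lift $u$ of $F$ with $|u|=1$ on
$\partial\D_{\rho_4}$. By \eqref{eq:cap}, \eqref{eq:jensen}, and Jensen's
formula, $|u(0)|\ge e^{-CH}$. Hence $Q(u)$ has at most $CH$ zeros in
$\D_{\rho_3}$. Let $q$ be the monic polynomial with these zeros. Harnack's
inequality for $Q(u)/q$ gives
\begin{equation}\label{eq:q}
 |q|\le e^{CH}\min\{|Q(u)|,|u|\}\quad\text{on }\overline\D_{\rho_2}.
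\end{equation}
Let $\varepsilon=e^{-C'H}$, with $C'$ large. Let $\tilde u$ be the
polynomial remainder of $u$ modulo $z^dq^3$. For a suitable $d$ with
$\ell\le d\le CH$, Cauchy's formula on $\partial\D_{\rho_4}$ gives
\[
 |u-\tilde u|\le\varepsilon^3|q|^3,\qquad
 P(\tilde u)=z^dq^3r,\qquad |z^dr|\le C\varepsilon^3
 \quad\text{on }\overline\D_{\rho_2},
\]
where $r$ is a polynomial vector of degree at most $CH$. In particular,
$\tilde u$ has no zero there. Put $\tilde F=[\tilde u]$.

Regard the coefficients of $\tilde u,q,r,y$ as variables, subject to
\begin{equation}\label{eq:model}
 P(\tilde u)=z^dq^3r,\qquad
 \tilde u_0\,(J+y)_i\equiv\tilde u_i\pmod{z^\ell}\quad(1\le i\le n).
\end{equation}
Use the squared Euclidean norm
$\|y\|^2+\varepsilon^2\|\tilde u\|^2+\varepsilon^2\|q\|^2
+\varepsilon^{-2}\|z^dr\|^2$, where the last three norms are Hardy norms
on $\D_{\rho_2}$. Our solution has bounded norm.

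\emph{Tangent vectors give sections.} Let $(\dot u,\dot q,\dot r,\dot y)$
solve the linearized equations, with norm at most one. Then
$dP_{\tilde u}(\dot u)=z^dq^2(3\dot qr+q\dot r)$. It follows that
$dP_u(\dot u)$ is divisible by $z^d$ and has norm at most
$e^{CH}\varepsilon|q|^2$ on $\D_{\rho_1}$. Correct the components of
$\dot u$ with index greater than $n$ so that it lies in $\ker dP_u$. By
Cramer's rule and \eqref{eq:q}, the correction is holomorphic, divisible
by $z^d$, and bounded by $|u|$.

The corrected vector is tangent to the cone over $Y$ where $Q(u)\ne0$,
hence everywhere. It defines a section $\xi$ of $F^*T_Y$ on $\D_{\rho_1}$
with $\xi\equiv\dot y$ modulo $z^\ell$. If $\tilde\xi$ is the field along
$\tilde F$ defined by $\dot u$, the same bounds give
$|\xi|\le C(1+|\tilde\xi|)$ in the Fubini--Study metric.

\emph{Bounding the sections.} The space of solutions of the linearized
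equations has dimension at most $CH$. Consider on it the functionals
\[
 \frac{(\dot u_i\tilde u_j-\dot u_j\tilde u_i)(z)}
 {|\tilde u(z)|^2(1+|\tilde F'(z)|)},\qquad z\in\D_{\rho_1}.
\]
Select a basis of their span whose determinant is at least half the
supremum. Every such functional is a combination of the selected ones with
coefficients at most $2$. For each selected point $z_a$, adjoin as
variables $z_a$ and the Hermitian matrix $\Pi_a$, with their standard
norms and the equation
\[
 |\tilde u(z_a)|^2\,\Pi_a=\tilde u(z_a)\tilde u(z_a)^*.
\]
A unit tangent vector of the enlarged real system satisfies
$|\tilde\xi(z_a)|\le C(1+|\tilde F'(z_a)|)$. Hence
$|\tilde\xi|\le CH(1+|\tilde F'|)$ on $\D_{\rho_1}$. The rational curve
$\tilde F$ has degree at most $CH$, so
\begin{equation}\label{eq:L2}
 \int_{\D_{\rho_1}}|\xi|_{\omega_0}^2\le CH^3.
\end{equation}

\emph{Conclusion.} There are at most $CH^2$ systems of this form. Their
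degrees and their numbers of variables and equations are at most $CH$.
Since $H\log H\le2\ell^2$, Lemma~\ref{lem:sard} gives a constant $C''$ and
a closed set $S$ of measure at most $e^{-C_0\ell^2}$ with the following
property. If $J+y\notin S$, the projection to $\dot y$ has Jacobian at
least $e^{-C''\ell^2}$ on the tangent space.

Its singular values are at most one, so at most $\ell/(8n)$ of them are
less than $e^{-8nC''\ell}$. Thus, on a real subspace of codimension at
most $\ell/(8n)$, every unit vector $\dot y$ has a preimage of norm at
most $e^{8nC''\ell}$. Recall that $k\le\ell/(4n)$. For each $i$, this
subspace therefore contains a unit vector whose only nonzero component is
the $i$th, a polynomial $p_i$ of degree less than $\ell/(2n)$. The
corresponding sections have determinant $\prod p_i$ modulo $z^\ell$ in the
chart. By multiplicativity of the Mahler measure, this product has norm at
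least $2^{-\ell}$. Normalizing the sections by \eqref{eq:L2} gives
\eqref{eq:free} with $\ell$ in place of $k$.
\end{proof}

\subsection{A multiplier for the barrier}

Let $s\in\C$ satisfy $s_-\le\re s\le\log R+1$, and write
$F(z)=f(e^{-s}z)$. For a section $\xi$ along $f$, let $\|\xi\|_{\rm all}$
and $\|\xi\|_{\rm in}$ be its $L^2$ norms for $\omega_0$ on $\D$ and on
$e^{-s}\D_{\rho_0}$. If $F\in\cA_k(J)$, then \eqref{eq:closed} and
$W\le4H_k$ give
\begin{equation}\label{eq:wall}
 |\partial W(\xi)|\le k^C\|\xi\|_{\rm in},\qquad
 |\cL W(\xi)|\le k^C\|\xi\|_{\rm in}^2.
\end{equation}

\begin{lemma}\label{lem:multiplier}
There is an integer $A\ge4n$, depending on $C_1$, with the following
property. If $F$ is $k$-free and $\ell=Ak$, there is a Blaschke product
$B$ of degree at most $2\ell$, divisible by $z^\ell$ and with zeros in
$e^{-s}\D_{\rho_1}$, such that every holomorphic section $\xi$ satisfies
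\[
 \|B\xi\|_{\rm in}\le e^{-k}\|B\xi\|_{\rm all}.
\]
\end{lemma}

\begin{proof}
We describe regions in the source coordinate of $F$. Fix
$\rho_0<\rho'<\rho''<\rho_1$, and let $\mathbb A$ be the annulus
$\rho''<|z|<\rho_1$. Put $\Delta=\Omega(\xi_1,\dots,\xi_n)$. Cramer's rule
gives $\Delta\xi=\sum a_i\xi_i$, where $a_i$ is $\Delta$ with $\xi_i$
replaced by $\xi$. Apply H\"older's inequality to the subharmonic
functions $|\Delta|^{2/n}$ and $|a_i|^{2/n}$. On $\D_{\rho''}$ we get
$|\Delta|\le C$ and $|a_i|\le C\|\xi\|_{L^2(\mathbb A)}$. Hence
$\|\Delta\xi\|_{\rm in}\le C\|\xi\|_{L^2(\mathbb A)}$.

By \eqref{eq:free}, $\Delta$ has at most $CC_1k$ zeros in $\D_{\rho'}$.
Let $B_0$ be the Blaschke product on the source of $f$ with these zeros.
Harnack's inequality gives $|B_0|\le e^{CC_1k}|\Delta|$ on $\D_{\rho_0}$,
while $|B_0|\ge e^{-CC_1k}$ on $\mathbb A$. For $B=z^\ell B_0$ we obtain
\[
 \|B\xi\|_{\rm in}\le e^{CC_1k}(\rho_0/\rho'')^\ell\|B\xi\|_{\rm all}.
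\]
Take $A$ large.
\end{proof}

\section{Extremal disks and enlargement}\label{sec:enlarge}

This section proves Proposition~\ref{prop:enlarge}. Fix a state
$(k,J,s_0)$, take $A$ from Lemma~\ref{lem:multiplier}, and set
\begin{equation}\label{eq:scales}
 \ell=Ak,\qquad N=2\ell,\qquad K=N/\epsilon^2,\qquad
 \Lambda=\lambda K^2,\qquad s_+=s_0+H_k/\Lambda.
\end{equation}
The parameters are chosen in the following order: the number $\eta$ of
Proposition~\ref{prop:gain}; then $\epsilon$ small and $\lambda\ge1$
large; then $k$ large; then $\delta$ small; and finally a regularization
parameter $\gamma$ small. Only $\delta$ and $\gamma$ depend on the state.
Unmarked constants $C,c$ are independent of all these parameters and of
$C_0,C_1,A$, provided the choices are made in this order.

\subsection{The functional and its minimizer}

A pair $(f,s)$ is \emph{admissible} if $f:\D\to Y$ is holomorphic of
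finite area, $s\in\C$ satisfies $s_-\le\re s\le s_+$, and
$F(z)=f(e^{-s}z)$ has $k$-jet $J$ and finite barrier. Write the $\ell$-jet
of $F$ as $J+y(F)$. The vector $y(F)$ lies in a ball of radius $C$ in
$\C^m$, where $m=n(\ell-k)$.

Let $S$ be the set in Proposition~\ref{prop:free}, viewed in $\C^m$. Let
$C_2$ be the constant obtained in \eqref{eq:laplace} below, and assume
$C_0\ge2nC_2+2$. On the ball of twice the radius, choose a smooth positive
density of integral at most $e^{-\ell^2}$ which exceeds $e^{2mC_2\ell}$ on
$S$. By~\cite{CNS}, it is the real Hessian determinant of a smooth convex
function $\varphi$ with zero boundary values. Alexandrov's estimate gives
$|\varphi|\le C\sqrt m\,e^{-\ell^2/2m}$. Thus
\begin{equation}\label{eq:phi}
 -1\le\varphi\le0,\qquad \Delta\varphi>e^{C_2\ell}\quad\text{on }S.
\end{equation}

Use the collar coordinate $t=-K\log|z|$, and put
$\mathsf w(t)=1-(1-t/10)_+^4$. Write $\mathsf w=w_1+w_2$ with
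$w_2=\chi\mathsf w$, where $0\le\chi\le1$ is supported in $[0,1]$ and
equals one near $0$. There is an absolute $c_0\in(0,1/2)$ such that
\begin{equation}\label{eq:weights}
 -(w_1+aw_2)''\ge\tfrac12|\mathsf w''|\quad(1-c_0\le a\le1),\qquad
 |w_1'|\le C\min\{\mathsf w,|\mathsf w''|\}.
\end{equation}
For $|a|=1-4/K$, let $f_a(x)=f(a+x/K)$ on $\D_3$. Define
\[
 \cR(f)=\fint_{|a|=1-4/K}\cR_0(f_a),\qquad
 \cS=A_{1-|z|^2}^{\omega_0}+C_Y(1+T^g)-T^{\omega_0}.
\]
By \eqref{eq:jensen}, $\cS\ge0$. Our functional is $\Phi=\Phi_0+h(\cX)$,
where
\begin{align*}
 \Phi_0&=A_{w_1}^g(f)+W(F)-\varphi(y(F))-2\Lambda(\re s-s_0),\\
 \cX&=A_{w_2}^g+K(1-\epsilon\cR)+\cP+k^{-1}\cS+\gamma(A_1^g+\cE),\\
 h(x)&=M\log(1+x/M),\qquad M=C_*\Lambda/K.
\end{align*}
Every summand of $\cX$ is nonnegative when $\epsilon C_\eta\le1$.

\begin{lemma}\label{lem:min}
For a suitable constant $C_*$, the functional $\Phi$ has a minimizer
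$(f,s)$ with the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item $f(\operatorname{supp}w_1)\subset U$ and
$A_{w_1}^\alpha(f)+W(F)\le4H_k$. In particular, $F$ is $k$-free.
\item $\cX(f)\le C\Lambda/K$ and $1-c_0\le h'(\cX(f))\le1$.
\item $K\int_{\{t\le10\}}\mathsf w\,|f'|^2dA\le C\Lambda$.
\item $\re s>s_-$, and Lemma~\ref{lem:frame} applies to $f$.
\item $\gamma A_1^g(f)\to0$ as $\gamma\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A minimizing sequence has bounded area and Green energy. A weak limit of
its area measures therefore has no atom in $\D$, and a subsequence
converges locally uniformly. We may also assume that $s$ converges modulo
$2\pi i$. The terms $A_1^g$ and $\cE$ are lower semicontinuous. The other
terms converge, since their weights vanish on $\partial\D$. Thus a
minimizer exists.

Let $\Phi_*$ be $\Phi_0$ with $\alpha$ in place of $g$. Let $m_*$ be its
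infimum over admissible pairs with $f(\operatorname{supp}w_1)\subset U$.
The given state shows that $-2H_k\le m_*\le H_k+1$. Every pair with
$\Phi_*\le2H_k$ satisfies
\begin{equation}\label{eq:low}
 A_{w_1}^\alpha+W\le4H_k,\qquad \re s\ge s_0-H_k/\Lambda>s_-+11/K.
\end{equation}
Integration by parts and $|u_\delta|\le C$ give $\Phi_0\ge\Phi_*-CK$.

Choose, independently of $\delta$, a pair in the definition of $m_*$ with
$\Phi_*\le m_*+1$. Replace it by
\begin{equation}\label{eq:cut}
 \bigl(f(e^{-11/K}\,\cdot),\ s-11/K\bigr).
\end{equation}
This does not change $F$ on the inner disk. The new closed disk lies in
$U$, and its $\alpha$-area, divided by $\pi$, is at most the old
$A_{w_1}^\alpha$. On it, $\cS\le CH_k$ for small $\delta$, and $\cP\to0$.
Since $h(x)\le x$, we get $\min\Phi\le m_*+C\Lambda/K$.

At the minimizer, $\cP$ is consequently bounded independently of $\delta$.
For small $\delta$, Lemma~\ref{lem:penalty} gives
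$f(\operatorname{supp}w_1)\subset U$. Hence $\Phi_0\ge m_*-CK$ and
$h(\cX)\le C\Lambda/K$, with $C$ independent of $C_*$. As $h'=e^{-h/M}$,
a large $C_*$ gives (ii). Since $\Lambda/K=o(H_k)$, we also have
$\Phi_*\le2H_k$, and \eqref{eq:low} gives (i).

Apply \eqref{eq:cut} to the minimizer. The resulting pair still satisfies
$\Phi_0\ge m_*-CK$. Therefore $\int_{\{t\le11\}}w_1|f'|^2\le C\Lambda/K$.
Together with $A_{w_2}^g\le\cX$, this proves (iii).

For (iv), we compare by dilation, as in~\cite{OAI}. Passing to
$(f(r\,\cdot),s+\log r)$ does not increase $\cE$, and changes all terms
other than $\cE$ and $A_1^g$ by $O(1-r)$. Minimality gives
$A_1^g(f)-A_1^g(f(r\,\cdot))=O(1-r)$.

Finally, let $m(\gamma)=\min\Phi$, and let $m(0)$ be the infimum for
$\gamma=0$ over pairs of finite Green energy. Then
$m(\gamma)\downarrow m(0)$, and (ii) gives
$\gamma A_1^g(f)\le2(m(\gamma)-m(0))$.
\end{proof}

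\subsection{The second variation}

Fix the minimizer, its frame $e$, and the Blaschke product $B$ of
Lemma~\ref{lem:multiplier}. Write $\|p\|_r$ for the quadratic mean of $p$
on $|z|=r$, and $\|p\|=\|p\|_1$. Call a holomorphic function $p$
\emph{slow} if $\|p\|_{1+2/N}\le C\|p\|$. Such a function satisfies
\begin{equation}\label{eq:slow}
 \int_\D|p'|^2+\sup_\D|p|^2\le CN\|p\|^2.
\end{equation}
The zeros of $B$ lie in a fixed compact subdisk. Hence $c\le|B|\le C$ and
$|B'|\le CN$ when $\bigl||z|-1\bigr|\le5/N$. In particular, multiplication
by $B$ preserves slowness.

Abbreviate $h'=h'(\cX(f))$. Let $\sigma$ be the measure in
\eqref{eq:green} for the weight $w_1+h'w_2$. By \eqref{eq:weights}, it is
positive, is supported in $\{t\le10\}$, has mass at most $CK$, and has
density at least $cK^2$ on $\{t\le8\}$. Collect the boundary terms in the
Hermitian form
\[
 \cB(\xi)=\Bigl(|\sigma|+\frac{h'C_Y}k\Bigr)\fint_{\partial\D}|\xi|^2
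 +h'\Bigl(\fint_{\partial\D}\theta_\delta(\xi,\xi)
 +\gamma\cL A_1^g(\xi)+\gamma\int_{\partial\D}|\xi|^2d\nu\Bigr).
\]
Lemmas~\ref{lem:frame} and~\ref{lem:min}(v), and
$\tr_g\theta_\delta\le1$, give for slow $b$
\begin{equation}\label{eq:Btrace}
 \cB(\xi)\le\cB(B\xi),\qquad
 \sum_i\cB(be_i)\le(n|\sigma|+C)\|b\|^2.
\end{equation}

Consider a holomorphic variation of $(f,s)$ with velocity $(\xi,\dot s)$.
The induced velocity of $F$ is $\hat\xi=\xi-\dot s\,zf'$. If $z^k$ divides
$\hat\xi$, we can preserve $J$ exactly: in graph coordinates, add to
$f+\tau\xi$ a polynomial in $z$ of order $\tau^2$. Since $\xi(0)=0$ and
$h''=-h'^2/M$, formulas \eqref{eq:green} and \eqref{eq:energy} turn
$\cL\Phi\ge0$ into
\begin{equation}\label{eq:stability}
 \int|\xi|^2d\sigma+h'\epsilon K\cL\cR(\xi)
 +\frac{h'}{\pi k}\|\xi\|_{\rm all}^2
 +\frac{h'^2}M|\partial\cX(\xi)|^2
 \le\cB(\xi)+\cL(W-\varphi)(\hat\xi).
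\end{equation}
This holds for $\dot s=0$, and for every $\dot s$ if $\re s<s_+$. By
Proposition~\ref{prop:gain}(i), for small $\epsilon$ the first two terms
have sum at least $\frac12\int|\xi|^2d\sigma$.

Suppose that $\dot s=0$ and $B$ divides $\xi$. Then $\varphi$ contributes
nothing. By \eqref{eq:wall} and Lemma~\ref{lem:multiplier}, half of the
third term absorbs $\cL W$. Hence
\begin{equation}\label{eq:reduced}
 \int|\xi|^2d\sigma+h'\epsilon K\cL\cR(\xi)
 +\frac ck\|\xi\|_{\rm all}^2\le\cB(\xi).
\end{equation}
Thus $\cB$ is nonnegative on multiples of $B$. Together with
\eqref{eq:Btrace}, this gives for slow $p_1,\dots,p_n$
\begin{equation}\label{eq:Bbound}
 \cB\Bigl(\sum p_ie_i\Bigr)\le n\sum_{i,j}\cB(Bp_ie_j)
 \le CK\sum\|p_i\|^2,\qquad
 \|Be_i\|_{\rm all}^2\le CkK.
\end{equation}

\subsection{The new jet is good}

\begin{lemma}\label{lem:jet}
The vector $y(F)$ does not belong to $S$.
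\end{lemma}

\begin{proof}
Work in the source coordinate of $F$ and in the chart at $x_0$. The means
of $\log(1/|B|)$ on circles of radius comparable to $r_*$ are at most
$C\ell$. Subharmonicity and \eqref{eq:Bbound} therefore bound the matrix
$e$ by $e^{C\ell}$ on $\D_{r_*}$. Lemma~\ref{lem:penalty} gives
$\log\det G(0)\ge-1$ for small $\delta$. By Harnack's inequality for the
determinant, the inverse matrix is bounded by $e^{C\ell}$ on
$\D_{r_*/2}$.

Let $B_1$ be the factor of $B$ whose zeros lie outside $\D_{r_*/2}$.
Consider the sections $z^jB_1e_i$ along $f$, for $k\le j<\ell$. Their
norms $\|\cdot\|_{\rm in}$ are at most $e^{C\ell}$, because
$|B_1|\le e^{C\ell}|B|$ outside $\D_{r_*}$. By \eqref{eq:stability},
\eqref{eq:wall}, and \eqref{eq:Bbound}, each has
$\cL\varphi\le e^{C\ell}$. The inverse of $B_1e$ is bounded by $e^{C\ell}$
on $\D_{r_*/4}$. By Cauchy's estimates, the jets of these sections thus
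form a basis of $\C^m$ with least singular value at least $e^{-C\ell}$.
Since $\varphi$ is convex,
\begin{equation}\label{eq:laplace}
 \Delta\varphi(y(F))\le e^{C_2\ell},
\end{equation}
where $C_2$ does not depend on $C_0,C_1,A$. Now use \eqref{eq:phi}.
\end{proof}

\subsection{The radius is maximal}

Write $f'=\sum c_ie_i$ and $r_N=1-4/N$. The first variation shows that a
disk which stops short must be fast.

\begin{lemma}\label{lem:fast}
If $\re s<s_+$, then $\Lambda\le C\|c\|_{r_N}^2$.
\end{lemma}

\begin{proof}
Put $\mu=\|c\|_{r_N}$. Decompose $zc=q+B\tilde q$, with the components of
$q$ in $H^2\ominus BH^2$. On the circle, $q/B$ has only negative Fourier
modes. Hence $\|q\|_r\le C\|q\|$ for $1\le r\le1+5/N$, and the components
of $q$ are slow. Moreover,
\[
 \|q\|^2=\langle zc,q\rangle\le\mu\|q\|_{1/r_N},
\]
so $\|q\|\le C\mu$ and $\|\tilde q\|_{r_N}\le C\mu$.

Take $\xi=\sum q_ie_i$ and $\dot s=1$. Then
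$\hat\xi=-B\sum\tilde q_ie_i$ does not move the $\ell$-jet to first order.
By Lemma~\ref{lem:multiplier} and \eqref{eq:Bbound},
$\|\hat\xi\|_{\rm in}\le e^{-k/2}\mu$. Thus \eqref{eq:stability} and
\eqref{eq:Bbound} give
\[
 \int|\xi|^2d\sigma\le CK\mu^2,\qquad
 |\partial\cX(\xi)|^2\le CMK\mu^2\le C\Lambda\mu^2.
\]
By \eqref{eq:closed}, \eqref{eq:weights}, and Lemma~\ref{lem:min}(iii),
\[
 |\partial A_{w_1}^g(\xi)|^2
 \le C\Bigl(K\int_{\{t\le10\}}\mathsf w|f'|^2\Bigr)
   \Bigl(\frac1K\int|\xi|^2d\sigma\Bigr)\le C\Lambda\mu^2.
\]
Vanishing of the first variation now yields
\[
 \Lambda=\partial A_{w_1}^g(\xi)+h'\partial\cX(\xi)+\partial W(\hat\xi)
 \le C\sqrt\Lambda\,\mu.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:radius}
For suitable $\eta,\epsilon,\lambda$, we have $\re s=s_+$.
\end{lemma}

\begin{proof}
Suppose otherwise. For $|z_0|=r_N$, the function
$p(z)=\sqrt{1-|z_0|^2}/(1-\bar z_0z)$ is slow and has norm one. For fixed
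$z\in\D$, the mean of $|p(z)|^2$ over $z_0$ is at most one. Let
$\mathbb A=\{1\le t\le8\}$. By Lemmas~\ref{lem:min}(iii)
and~\ref{lem:fast}, we can choose $z_0$ so that
\begin{equation}\label{eq:point}
 \Lambda+K\int_{\mathbb A}|p|^2|f'|^2\le C\mu_0^2,\qquad
 \mu_0=|c(z_0)|.
\end{equation}

\emph{An upper bound for the trace.} Put $b=Bp$. Expansion in monomials
and \eqref{eq:slow} give $|\sigma|-\int|b|^2d\sigma\le CN$. By
Lemma~\ref{lem:penalty},
\[
 \int|b|^2(\log\det G)^-d\sigma\le CNK\cP(f)/\Gamma_\delta\le1
\]
for small $\delta$. Sum \eqref{eq:reduced} over the sections $be_i$ and
use \eqref{eq:Btrace}. After division by $K$, we get
\[
 \frac1K\int|b|^2D(e)\,d\sigma+h'\epsilon\sum_i\cL\cR(be_i)
 \le CN/K=C\epsilon^2.
\]
Proposition~\ref{prop:gain}(i) and $\tr G\le2D(e)+2n$ then give
\begin{equation}\label{eq:upper}
 \frac1K\int|b|^2D(e)\,d\sigma\le CC_\eta\epsilon,\qquad
 \sum_i\cL\cR(be_i)\le C\epsilon.
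\end{equation}

\emph{A lower bound for the trace.} Give the circle $|a|=1-4/K$ the
probability measure with density proportional to $|b(a)|^2$. The
normalizing factor is comparable to one. This measure is comparable to the
harmonic measure of that circle at $z_0$. Along $f_a$, use the frame
\[
 e^a(x)=\frac{b(a+x/K)}{b(a)}\,e(a+x/K).
\]
The scalar factor is $1+O(\epsilon^2)$. The coefficient vector of
$f_a'(0)$ in this frame is $c(a)/K$. By \eqref{eq:upper} and
\eqref{eq:point}, the expectations satisfy
\begin{equation}\label{eq:expect}
 \mathbb E\int_{\D_3}D(e^a)\le CC_\eta\epsilon\le1,\qquad
 \mathbb E\int_{\D_3}|f_a'|^2\le C\mu_0^2/K^2.
\end{equation}
Now \eqref{eq:submean} gives $\mathbb E\log^+(|c(a)|/\mu_0)\le C$. The
submean inequality at $z_0$ then gives
$\mathbb E\log^-(|c(a)|/\mu_0)\le C$. Hence, with probability at least
$0.95$,
\[
 |c(a)|^2\ge\mu_0^2/C_4,\qquad
 \int_{\D_3}|f_a'|^2\le C_4\mu_0^2/K^2,
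\]
where $C_4>1$ is independent of $\eta,\epsilon,\lambda$.

Choose $\eta=C_4^{-2}$. By \eqref{eq:point}, $\mu_0^2/K^2\ge\lambda/C$.
For small $\epsilon$ and large $\lambda$, Proposition~\ref{prop:gain}(iii)
therefore applies with probability at least $0.9$. Part (ii) applies
except on the event $\int D(e^a)>\epsilon_\eta$. By part (i) and
\eqref{eq:expect}, the negative contribution of this event tends to zero
with $\epsilon$. Thus, for small $\epsilon$,
\[
 \mathbb E\sum_i\cL\cR_0(e_i^a)\ge0.9n-0.2n-0.1.
\]
So $\sum_i\cL\cR(be_i)$ is bounded below by a positive constant
independent of $\epsilon$. This contradicts \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:enlarge}]
By Lemma~\ref{lem:jet}, the $\ell$-jet $J'$ of $F$ is good. By
Lemmas~\ref{lem:radius} and~\ref{lem:min}(i), the restriction of $F$ to
the closed disk of radius $\exp(s_+-11/K)$ takes values in $U$. On this
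disk, $\pi^{-1}\int F^*\alpha+W(F)\le4H_k\le H_\ell$. Finally,
\[
 s_+-\frac{11}K-s_0=\frac{\epsilon^4}{4\lambda A^2\log k}-\frac{11}K.
\]
For large $k$, we may take $c_*=\epsilon^4/(8\lambda A^2)$.
\end{proof}

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Theorem~\ref{thm:runge}]
Say that a complex manifold has property (R) if Theorem~\ref{thm:disk}
holds with this manifold in place of $U$. Complex tori have (R), by Taylor
approximation on the universal cover. The property passes to products. It
descends along unramified coverings, because disks lift. It also passes to
the complement of an analytic subset of codimension at least two. Indeed,
in graph coordinates one can add $z^{k_0}v$ to an approximating disk, and
a generic small $v$ makes the closed disk avoid the subset.

By the decomposition theorem of H\"oring and Peternell~\cite{HP}, $Z$ has
a finite cover, \'etale in codimension one, which is a product of an
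abelian variety and varieties of the kind considered in
Section~\ref{sec:construction}. The cover is \'etale over $V$, by purity.
The preimage of $V$ is obtained from the product of the regular loci by
removing a subvariety of codimension at least two. Hence $V$ has (R).

Choose a dense sequence $(x_j)$ and a complete metric on $V$. After
rescaling, (R) gives a first approximation $F_1$ of $F_0$ which is
holomorphic near $\overline\D$. Suppose that $F_j$ is holomorphic near
$\overline\D_j$. Extend it continuously over $[j,j+1/2]$ by a path ending
at $x_j$. Mergelyan's theorem for manifold-valued maps~\cite{For19}
approximates this extension, with the same jet at $0$, by a holomorphic
map $G$ on a bounded simply connected neighborhood. Let $\phi$ be a
Riemann map of this neighborhood with $\phi(0)=0$. Approximate $\phi$ by a
polynomial $p$ with the same jet. Use (R) to approximate
$G\circ\phi^{-1}$ by a map $\tilde G$ on a disk containing
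$p(\overline\D_{j+1})$ in its interior, and set $F_{j+1}=\tilde G\circ p$.
With small summable errors, the maps $F_j$ converge to the required map
$\C\to V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lang}]
A uniruled manifold is covered by rational curves. Otherwise, let $X'$ be
a good minimal model, and let $X'\to Y'$ be the fibration defined by a
multiple of $K_{X'}$. Since $X$ is not of general type, its general fiber
$Z$ has positive dimension. It has terminal singularities, and
$K_Z\equiv0$ by adjunction. Theorem~\ref{thm:runge} gives an entire curve
through any regular point of $Z$, with dense image in $Z$. If the point
lies where $X'$ is isomorphic to $X$, the curve lifts to a meromorphic map
$\C\to X$, which is holomorphic. When $\kappa(X)=0$, we have $Z=X'$, and
the lift is dense in $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
Projective manifolds of dimension at most three are uniruled or have a
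good minimal model~\cite{Flips}. If $\kappa(X)\ge\max\{0,\dim X-3\}$, the
general fiber of the Iitaka fibration therefore has one. By Lai's
theorem~\cite{Lai}, so does $X$. Apply Theorem~\ref{thm:lang}.
\end{proof}

\end{document}
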